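\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bF}{\mathbf F}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\C}{\mathcal C}
\newcommand{\Svn}{\mathcal S_{v_n}}
\newcommand{\MUb}{\overline{MU}}
\newcommand{\sm}{\wedge}
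\newcommand{\ra}{\rightarrow}
\newcommand{\cone}{/\!\!/}

\begin{document}

\title[Nilpotence and the periodic homology of loop spaces]{Nilpotence for finitely presented ring spectra and the periodic homology of loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Telescope Conjecture is false at heights $n \geq 2$, and so is its analogue for spaces. We show that the unstable statement nevertheless holds for loop spaces of finite complexes.

Our first main theorem says that if $f$ is a map between $(k-1)$--connected finite complexes, then $\Omega^k f$ is a $K(n)$--equivalence if and only if it is a $T(n)$--equivalence. Barkan, Heuts and Shi have asked whether every $T(n)$--equivalence of spaces is a $T(i)$--equivalence for $0<i<n$. We deduce a positive answer for these maps, but do not settle the question for arbitrary spaces. We also show that the $K(n)$--localized Bousfield--Kuhn functor detects equivalences between compact $v_n$--periodic spaces.

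These results come from our second main theorem, which extends the Nilpotence Theorem: for $1 \leq k < \infty$, a finitely presented map of $\E_k$--ring spectra is an equivalence as soon as it is an $MU$--equivalence. No connectivity is assumed. The main step is to construct a sequence of $\E_k$--rings, each Bousfield equivalent to the sphere, whose colimit annihilates all $MU$--acyclic spectra.
\end{abstract}

\maketitle

\section{Introduction and main results} \label{introduction}

At each prime $p$ and height $n \geq 1$ there are two periodic homology theories to choose from. Morava $K$--theory $K(n)$ is the one that can be computed. The telescope $T(n)$ of a $v_n$ self map of a finite type $n$ complex is the one that governs periodic homotopy groups. Every $T(n)$--equivalence is a $K(n)$--equivalence. The converse is the Telescope Conjecture, which R.~Burklund, J.~Hahn, I.~Levy and T.~Schlank \cite{bhls} disproved for all $n \geq 2$.

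This failure affects unstable homotopy theory. By work of A.~K.~Bousfield \cite{b2}, recently sharpened by S.~Barkan, G.~Heuts and Y.~Shi \cite{bhs}, the periodic homotopy groups of a space are controlled by the telescopic homology of its loop space, and in general one cannot substitute Morava $K$--theory. Conversely, there are theorems about Morava $K$--theory with no known telescopic analogue. Bousfield \cite[Thm.~1.1]{b1} proved that a $K(n)$--equivalence of spaces is a $K(i)$--equivalence for $0<i<n$, and Question 2 of \cite{bhs} asks whether the same is true with $T$ in place of $K$.

We show that both difficulties disappear for loop spaces of finite complexes.

\begin{thm} \label{loop theorem}
Let $k, n \geq 1$, and let $f: X \ra Y$ be a map of pointed $(k-1)$--connected spaces. Suppose that $X$ and $Y$ are finite complexes, or more generally that $Y$ is obtained from $X$ by attaching finitely many cells. Then $\Omega^k f$ is a $K(n)$--equivalence if and only if it is a $T(n)$--equivalence.
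\end{thm}

\begin{cor} \label{height cor}
Let $f$ be as in Theorem~\ref{loop theorem}. If $\Omega^k f$ is a $T(n)$--equivalence, then it is a $T(i)$--equivalence for $0<i<n$.
\end{cor}

\begin{ex}
Theorem~\ref{loop theorem} needs its finiteness hypothesis. For $n \geq 2$ there is a nonzero $T(n)$--local spectrum $E$ which is $K(n)$--acyclic \cite{bhls}, and there is a connected space $Z$ with $L_{T(n)}\Sigma^{\infty}Z \simeq E$ \cite{b2}. By the James splitting, $\Omega \Sigma Z$ is $K(n)$--acyclic but not $T(n)$--acyclic.
\end{ex}

\begin{rem}
Corollary~\ref{height cor} answers the question of Barkan, Heuts and Shi for this class of maps only. We do not know the answer for arbitrary maps of spaces.
\end{rem}

The case $k=1$ gives a criterion for periodic equivalences in terms of a single Morava $K$--theory.

\begin{cor} \label{homotopy cor}
Let $f: X \ra Y$ be a map between simply connected finite complexes whose reduced integral homology groups are finite $p$--groups.
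\begin{enumerate}
\item If $\Omega f$ is a $K(n)$--equivalence, then $f$ is a $v_i$--periodic equivalence for $1 \leq i \leq n$. The converse holds if $f$ is $(n+2)$--connected.
\item $\Omega X$ is $K(n)$--acyclic if and only if $X$ is $(n+1)$--connected and its $v_i$--periodic homotopy groups vanish for $1 \leq i \leq n$.
\end{enumerate}
\end{cor}

For these spaces, the corollary proves Theorems 1.11 and 1.12 of \cite{bhs}, which are stated there conditionally on Question 2.

There is a companion result for the $\infty$--category $\Svn$ of $v_n$--periodic spaces of \cite{heuts}. Let $\Phi$ denote the Bousfield--Kuhn functor from $\Svn$ to $T(n)$--local spectra.

\begin{thm} \label{BK theorem}
Let $f$ be a map between compact objects of $\Svn$. If $\Phi f$ is a $K(n)$--equivalence, then $f$ is an equivalence.
\end{thm}

Behind all of this is a stable theorem that does not mention height. Call a map $f: A \ra B$ of $\E_k$--ring spectra {\em finitely presented} if $B$ is a compact object of the $\infty$--category of $\E_k$--rings under $A$. This holds, for instance, when $B$ is built from $A$ by attaching finitely many $\E_k$--cells.

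\begin{thm} \label{ring theorem}
Let $1 \leq k < \infty$, let $f: A \ra B$ be a finitely presented map of $\E_k$--rings, and let $\Lambda$ be any $\E_k$--ring. If $f \sm \Lambda \sm MU$ is an equivalence, then so is $f \sm \Lambda$.
\end{thm}

\begin{cor} \label{ring cor}
Let $1 \leq k < \infty$. A finitely presented map of $\E_k$--rings is a $K(n)$--equivalence if and only if it is a $T(n)$--equivalence.
\end{cor}

Theorem~\ref{ring theorem} rests on two propositions.

For a map $\epsilon: F \ra S$ to the sphere spectrum, let $S \cone \epsilon$ be the free $\E_k$--ring on the pointed spectrum $S \ra \operatorname{cofiber}(\epsilon)$. Let $\MUb$ be the cofiber of $S \ra MU$. The first $k+1$ connecting maps in the Adams--Novikov resolution of the sphere compose to a map
$$ \iota: \Sigma^{-(k+1)} \MUb^{\sm (k+1)} \ra S.$$
Give $\MUb^{\sm(k+1)}$ a cell structure of finite type with only even cells. Let $\iota_j$ be the restriction of $\iota$ to the desuspended $2j$--skeleton, and put $Q_j = S \cone \iota_j$. We obtain a sequence of $\E_k$--rings $Q_1 \ra Q_2 \ra \cdots$, with colimit $Q_{\infty}$.

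\begin{prop} \label{cone prop}
Let $M$ be a spectrum.
\begin{enumerate}
\item If $M \sm Q_j \simeq *$ for some finite $j$, then $M \simeq *$.
\item If $M \sm MU \simeq *$, then $M \sm Q_{\infty} \simeq *$.
\end{enumerate}
\end{prop}

Part (1) is the heart of the paper. Its proof compares the cells of $Q_j$ with a vanishing line supplied by the second proposition. That proposition is not new: it comes from constructions of S.~Mitchell \cite{mitchell} and J.~Smith (see \cite{hs} and \cite[App.~C]{orange}). We include a proof of the form we need.

\begin{prop} \label{line prop}
For every $d$ there is a nonzero finite spectrum $W$ with only even cells, and a constant $c \geq 0$, such that
$$ \Ext^{s,t}_{MU_*MU}(MU_*, MU_*(W \sm DW)) = 0 \quad \text{for } t < ds - c.$$
\end{prop}

Some comparison with earlier work is in order.

The map from $A$ to the zero ring is finitely presented. In this case Theorem~\ref{ring theorem} says that an $MU$--acyclic ring spectrum is contractible, which is a form of the Nilpotence Theorem of E.~Devinatz, M.~Hopkins and J.~Smith \cite{dhs}. Applied to endomorphism rings, their theorem also shows that $MU$ detects equivalences between compact {\em modules}. This does not cover Theorem~\ref{ring theorem}, since a finitely presented $A$--algebra is rarely a compact $A$--module. We do not reprove their theorem: it enters our argument through the Thick Subcategory Theorem of \cite{hs}.

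In \cite{dhs}, $MU$ is written as the colimit of Ravenel's ring spectra $X(m)$. These cannot take the place of the $Q_j$, because for large $m$ their Bousfield classes are smaller than that of the sphere \cite[\S 3]{rav84}. Closer to Proposition~\ref{cone prop} is a result of Burklund, D.~Clausen and Levy, reported in \cite{benmoshe}: Morava $E$--theory is the $T(n)$--local colimit of the finite Galois extensions of the $T(n)$--local sphere. We do not use that result, and our rings exist before any chromatic localization.

Measuring $\E_k$--cells against Adams filtration in a deformation of the stable category, with filtration $k+1$ as the threshold, is an idea from Burklund's work on Moore spectra \cite{burklund}. Playing a vanishing line of small slope against the Thick Subcategory Theorem goes back to Hopkins and Smith.

Here is the plan. Proposition~\ref{line prop} is proved in \S\ref{line section}, with one lemma left to the appendix. In \S\ref{cone section} we lift the rings $Q_j$ to filtered spectra and prove Proposition~\ref{cone prop}. Theorem~\ref{ring theorem} and its corollary follow in \S\ref{ring section}. The applications to loop spaces are in \S\ref{loop section}, and Theorem~\ref{BK theorem} is proved in \S\ref{BK section}.

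All spectra, including $S$ and $MU$, are localized at $p$. The integral form of Theorem~\ref{ring theorem} follows by treating one prime at a time. We use $\infty$--categories as in \cite{ha}. Recall that a smash product of $\E_k$--rings is an $\E_k$--ring, and that sifted colimits of $\E_k$--rings are computed on underlying spectra. We write $L_n^f$ for localization with respect to $T(0) \vee \dots \vee T(n)$. It is smashing, so $L_n^fS$ is an idempotent $\E_\infty$--ring.

\section{Vanishing lines and Proposition~\ref{line prop}} \label{line section}

Let $I = (p, v_1, v_2, \dots) \subset BP_*$, and let
$$P_* = BP_*BP/I = \F_p[t_1, t_2, \dots].$$
Its dual $P$ is the algebra of reduced powers, where $\mathcal P^i$ means $Sq^{2i}$ if $p=2$. It acts on the mod $p$ cohomology of any spectrum with only even cells. Let $P(r) \subset P$ be the finite sub Hopf algebra generated by the $\mathcal P^{p^i}$ with $i \leq r$. It agrees with $P$ in degrees below $d_r = 2(p-1)p^{r+1}$.

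The following lemma is proved in the appendix.

\begin{lem} \label{free lem}
For each $r$ there is a nonzero finite spectrum $W$ with only even cells such that $H^*(W;\F_p)$ is free over $P(r)$.
\end{lem}

Freeness gives a vanishing line by a classical argument of Adams.

\begin{lem} \label{adams lem}
Let $N$ be a $P$--module which is free over $P(r)$ and zero in degrees below $b$. Then $\Ext_P^{s,t}(N,\F_p) = 0$ for $t < d_r s + b$.
\end{lem}

\begin{proof}
The $P$--module $P \otimes_{P(r)} N$ is free. The action map $P \otimes_{P(r)} N \ra N$ is onto, and is bijective in degrees below $b + d_r$. It splits over $P(r)$, and $P$ is free over $P(r)$. So the kernel is projective over $P(r)$ and bounded below, and hence free over $P(r)$. Iterating, we get a free resolution of $N$ whose $s^{th}$ term vanishes below degree $b + sd_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{line prop}]
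Choose $r$ with $d_r \geq d$, and take $W$ from Lemma~\ref{free lem}. Put $E = W \sm DW$, and let $-c$ be the dimension of its bottom cell. As we work $p$--locally, we may compute the Ext groups with $BP$.

Filter the cobar complex of $BP_*E$ by powers of $I$, as in the algebraic Novikov spectral sequence \cite[\S 4.4]{green}. Since $BP_*E$ is free over $BP_*$, the $i^{th}$ graded piece is the cobar complex of the $P_*$--comodule
$$ I^i/I^{i+1} \otimes H_*(E;\F_p).$$
The dual $P$--module vanishes below degree $-c$. It has $H^*(W;\F_p)$ as a tensor factor, so it is free over the Hopf algebra $P(r)$. By Lemma~\ref{adams lem}, every graded piece has zero cohomology in bidegree $(s,t)$ when $t < ds - c$.

In each bidegree the cobar complex is a finitely generated $\Z_{(p)}$--module, on which the $I$--adic and $p$--adic topologies agree. Thus its $p$--completion has zero cohomology in these bidegrees, and so does the complex itself.
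\end{proof}

\section{Filtered spectra and Proposition~\ref{cone prop}} \label{cone section}

\subsection{The Adams--Novikov filtration}

We use the filtered model of the Adams--Novikov spectral sequence from \cite{gikr}, with a change of indexing.

A filtered spectrum is a diagram $\cdots \ra \bX^{w+1} \ra \bX^w \ra \cdots$ indexed by $w \in \Z$. Its {\em realization} is its colimit. Filtered spectra are symmetric monoidal under Day convolution, and realization is symmetric monoidal and preserves colimits. For a bounded below spectrum $X$, define
$$ \Gamma(X)^w = \Tot \tau_{\geq w}(X \sm MU^{\sm (\bullet+1)}).$$
The functor $\Gamma$ is lax symmetric monoidal. So $\bS = \Gamma(S)$ is an $\E_{\infty}$--algebra, and each $\Gamma(X)$ is an $\bS$--module. We need four properties.

\begin{enumerate}
\item[($\Gamma$1)] The realization of $\Gamma(X)$ is $X$.
\item[($\Gamma$2)] $\Gamma(\Sigma^a X)^w \simeq \Sigma^a \Gamma(X)^{w-a}$.
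\item[($\Gamma$3)] $\Gamma$ preserves those cofiber sequences which induce short exact sequences in $MU$--homology.
\item[($\Gamma$4)] $\lim_w \Gamma(X)^w \simeq *$, and
$$\pi_{t-s}\big(\Gamma(X)^t/\Gamma(X)^{t+1}\big) \cong \Ext^{s,t}_{MU_*MU}(MU_*,MU_*X).$$
\end{enumerate}

For ($\Gamma$1), the truncation does nothing when $w$ is small, and bounded below spectra are $MU$--nilpotent complete. Property ($\Gamma$2) is clear. For ($\Gamma$3), each $MU^{\sm (q+1)}$ is a free $MU$--module, so the sequence is short exact on homotopy in each cosimplicial degree and stays a cofiber sequence after truncation. Property ($\Gamma$4) holds because $\Tot$ commutes with limits and cofibers.

From now on we work with $\bS$--modules, and write $\otimes$ for their tensor product. By ($\Gamma$1), realization is a symmetric monoidal, colimit preserving functor from $\bS$--modules to spectra.

\subsection{Cells}

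Let $\bS^{a,w}$ be the free $\bS$--module with $[\bS^{a,w}, \bX] = \pi_a(\bX^w)$. We call it a {\em cell} of {\em dimension} $a$ and {\em excess} $w-a$. Both numbers are additive under $\otimes$. Suspension raises the dimension by one and lowers the excess by one.

By ($\Gamma$2), $\Gamma(S^a) \simeq \bS^{a,a}$. So by ($\Gamma$3), if $F$ is a finite spectrum with only even cells, then $\Gamma(F)$ is a finite extension of cells of excess $0$, with the same dimensions as the cells of $F$.

For positive integers $L$ and $N$, let $\C(L,N)$ be the class of colimits of sequences $0 = \bX_0 \ra \bX_1 \ra \cdots$ in which each cofiber is a finite sum of cells whose dimension $a$ and excess $e$ satisfy
\begin{equation} \label{cell eq}
e \geq N \quad \text{and} \quad a \leq Le.
\end{equation}
If $\bX \in \C(L,N)$ and $\bY \in \C(L,N')$, then the product filtration shows that $\bX \otimes \bY \in \C(L,N+N')$.

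\begin{lem} \label{null lem}
For every $L$ there is an $N$, and a nonzero finite spectrum $W$ with only even cells, such that every map from an object of $\C(L,N)$ to $\Gamma(W \sm DW)$ is null.
\end{lem}

\begin{proof}
Apply Proposition~\ref{line prop} with $d = L+2$ to get $W$ and $c$. Put $\bY = \Gamma(W \sm DW)$ and $N = c+L+3$.

Let $a$ and $e$ satisfy (\ref{cell eq}), and let $w = a+e$. We claim that $\pi_a(\bY^w) = 0$. Suppose that $t \geq w$ and that $t-s$ is $a$ or $a+1$. Then $s \geq e-1 > c+L+1$, so
$$ t \leq s + Le + 1 \leq (L+1)s + L+1 < (L+2)s - c.$$
By ($\Gamma$4), the groups $\pi_a$ and $\pi_{a+1}$ of $\bY^t/\bY^{t+1}$ vanish for all $t \geq w$. The same then holds for $\bY^w/\bY^t$. As $\bY^w = \lim_t \bY^w/\bY^t$, the Milnor sequence proves the claim.

Now let $\bX = \colim \bX_i$ be in $\C(L,N)$. By the claim, $[\bX_{i+1}/\bX_i, \bY] = 0$. Hence each $[\bX_i,\bY]$ is zero, and each map $[\Sigma \bX_{i+1},\bY] \ra [\Sigma \bX_i,\bY]$ is onto. A second Milnor sequence gives $[\bX,\bY]=0$.
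\end{proof}

\subsection{The cells of $Q_j$}

Fix $j$, and let $J \ra S$ be the fiber of the unit $S \ra Q_j$.

\begin{lem} \label{cell lem}
The map $J \ra S$ is the realization of a map of $\bS$--modules $\bJ \ra \bS$ with $\bJ \in \C(2j+k,1)$.
\end{lem}

\begin{proof}
The cofiber sequences
$$ \MUb^{\sm i} \ra MU \sm \MUb^{\sm i} \ra \MUb^{\sm (i+1)}$$
split after smashing with $MU$, so $\Gamma$ preserves them. Composing the resulting connecting maps gives a map $\Sigma^{-(k+1)}\Gamma(\MUb^{\sm(k+1)}) \ra \bS$ which realizes $\iota$. Let $F$ be the $2j$--skeleton of $\MUb^{\sm(k+1)}$, and put $\bF = \Sigma^{-(k+1)}\Gamma(F)$. By restriction we get a map $\bF \ra \bS$ which realizes $\iota_j$. The module $\Sigma \bF$ is a finite extension of cells of excess $k$ and dimension at most $2j$.

Let $\bQ$ be the free $\E_k$--algebra in $\bS$--modules on the pointed object $\bS \ra \bS/\bF$. Realization is symmetric monoidal and preserves colimits, so it takes $\bQ$ to $Q_j$. Let $\bJ$ be the fiber of $\bS \ra \bQ$.

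The algebra $\bQ$ is the colimit of a sequence $\bS = \bQ_{(0)} \ra \bQ_{(1)} \ra \cdots$ with
$$ \bQ_{(m)}/\bQ_{(m-1)} \simeq \big(\Conf_m(\R^k)_+ \sm (\Sigma \bF)^{\otimes m}\big)_{h\Sigma_m}.$$
To see this, regard $\bS \ra \bS/\bF$ as a two step increasing filtration of $\bS/\bF$, and form the free algebra in increasingly filtered modules. Passage to the colimit and passage to the associated graded are both symmetric monoidal and preserve colimits. So the colimit is $\bQ$, and the associated graded is the free $\E_k$--algebra on $\Sigma \bF$ placed in grading one.

The configuration space $\Conf_m(\R^k)$ is equivariantly homotopy equivalent to a finite free $\Sigma_m$--complex of dimension at most $(k-1)(m-1)$ \cite{bz}. Filtering by its skeleta shows that $\bQ_{(m)}/\bQ_{(m-1)}$ is a finite extension of modules $\Sigma^b (\Sigma \bF)^{\otimes m}$ with $0 \leq b \leq (k-1)m$. The cells of such a module have excess and dimension
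$$ e = km - b \geq m \quad \text{and} \quad a \leq 2jm + b \leq (2j+k)m \leq (2j+k)e.$$
Finally, $\bJ = \Sigma^{-1}(\bQ/\bS)$ is built from the desuspensions of these cells for $m \geq 1$. Desuspension raises $e$ and lowers $a$, so $\bJ \in \C(2j+k,1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{cone prop}}

We begin with (1). Choose $N$ and $W$ as in Lemma~\ref{null lem}, for $L = 2j+k$. By Lemma~\ref{cell lem}, $\bJ^{\otimes N}$ lies in $\C(L,N)$. So the composite $\bJ^{\otimes N} \ra \bS \ra \Gamma(W \sm DW)$ is null. Passing to realizations, we find that
\begin{equation} \label{null eq}
J^{\sm N} \ra S \ra W \sm DW
\end{equation}
is null.

Suppose that $M \sm Q_j \simeq *$. Then $M \sm J \ra M$ is an equivalence, and hence so is $M \sm J^{\sm N} \ra M$. By (\ref{null eq}), the map $M \ra M \sm W \sm DW$ is null. This map is adjoint to the identity of $M \sm W$, so $M \sm W \simeq *$. Now $W$ has nonzero rational homology, so by the Thick Subcategory Theorem \cite{hs} the thick subcategory it generates contains $S$. Thus $M \simeq *$.

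For (2), the free functor preserves sequential colimits, so $Q_{\infty} \simeq S \cone \iota$. In particular, the composite of $\iota$ with the unit of $Q_{\infty}$ is null. The cofiber of $\iota$ is a finite extension of spectra of the form $MU \sm X$. So if $M \sm MU \simeq *$, then $M \sm \iota$ is an equivalence, and therefore $M \ra M \sm Q_{\infty}$ is null. The $Q_{\infty}$--linear extension of this map is the identity of $M \sm Q_{\infty}$, which is then null as well. \qed

\section{The proofs of Theorem~\ref{ring theorem} and Corollary~\ref{ring cor}} \label{ring section}

\begin{proof}[Proof of Theorem~\ref{ring theorem}]
Put $\Lambda_j = \Lambda \sm Q_j$ for $1 \leq j \leq \infty$. Then $A \sm \Lambda_j$ and $B \sm \Lambda_j$ are $\E_k$--rings under $A$. Let $C$ be the cofiber of $f$ in spectra. By hypothesis $C \sm \Lambda \sm MU \simeq *$. So by Proposition~\ref{cone prop}(2), the map $f \sm \Lambda_{\infty}$ is an equivalence.

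Write $\Map_A$ for the space of maps of $\E_k$--rings under $A$. Since $B$ is compact, it follows that
$$ \colim_j \Map_A(B, A \sm \Lambda_j) \ra \colim_j \Map_A(B, B \sm \Lambda_j)$$
is an equivalence. The target contains the point given by the maps $B \ra B \sm \Lambda_j$ induced by the units of the $\Lambda_j$. Lifting this point, we find a finite $j$ and a map
$$g: B \ra A \sm \Lambda_j$$
such that $(f \sm \Lambda_j) \circ g$ is homotopic to the unit map $B \ra B \sm \Lambda_j$. Because $g$ is a map under $A$, the composite $g \circ f$ is homotopic to the unit map $A \ra A \sm \Lambda_j$.

Now regard $g$ just as a map of spectra, and extend it to a map of right $\Lambda_j$--modules
$$\bar g: B \sm \Lambda_j \ra A \sm \Lambda_j.$$
A map out of an induced module is determined by its restriction along the unit map. So the two homotopies above show that $\bar g$ is inverse to $f \sm \Lambda_j$. Thus $C \sm \Lambda \sm Q_j \simeq *$, and Proposition~\ref{cone prop}(1) gives $C \sm \Lambda \simeq *$.
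\end{proof}

\begin{proof}[Proof of Corollary~\ref{ring cor}]
There is a finite spectrum $V$ of type $n$ which is an $\E_k$--ring. For $k=1$ one can take the endomorphism ring of any type $n$ complex, and in general one can take a generalized Moore spectrum, by Burklund's theorem \cite{burklund}.

The $\E_k$--ring $\Lambda = V \sm L_n^fS$ is a telescope of $V$, so it is Bousfield equivalent to $T(n)$. The spectrum $\Lambda \sm MU$ is Bousfield equivalent to $V \sm v_n^{-1}BP$, and hence to $K(n)$, by \cite[Thm.~2.1]{rav84}. So Theorem~\ref{ring theorem} says that a finitely presented $K(n)$--equivalence is a $T(n)$--equivalence. The converse holds for all maps.
\end{proof}

\section{Loop spaces and the proofs of Theorem~\ref{loop theorem} and its corollaries} \label{loop section}

\begin{lem} \label{compact lem}
The functor $\Sigma^{\infty}_+\Omega^k$, from pointed $(k-1)$--connected spaces to $\E_k$--rings, preserves colimits and compact objects. It takes a map $f$ as in Theorem~\ref{loop theorem} to a finitely presented map.
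\end{lem}

\begin{proof}
By the recognition principle \cite[\S 5.2.6]{ha}, $\Omega^k$ identifies pointed $(k-1)$--connected spaces with grouplike $\E_k$--spaces. So our functor is left adjoint to $R \mapsto B^kGL_1(R)$. The right adjoint preserves filtered colimits, as one sees on homotopy groups. This proves the first statement.

For the second, let $A = \Sigma^{\infty}_+\Omega^kX$, and let $R$ be an $\E_k$--ring under $A$. Then $\Map_A(\Sigma^{\infty}_+\Omega^kY, R)$ is the space of extensions of the adjoint map $X \ra B^kGL_1(R)$ over $Y$. Up to homotopy, $Y$ is obtained from $X$ by attaching finitely many cells. So this space of extensions commutes with filtered colimits in $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loop theorem}]
By Lemma~\ref{compact lem}, we may apply Corollary~\ref{ring cor} to $\Sigma^{\infty}_+\Omega^kf$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{height cor}]
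The map $\Omega^kf$ is a $K(n)$--equivalence of spaces. By \cite[Thm.~1.1]{b1} it is a $K(i)$--equivalence for $0<i<n$. Now apply Theorem~\ref{loop theorem} at height $i$.
\end{proof}

For the second corollary we quote three results from \cite{bhs}. They are stated there in terms of `parametric' equivalences. For a map $f$ of connected spaces, being a parametric $T(i)$--equivalence means exactly that $\Omega f$ is a $T(i)$--equivalence \cite[\S 2.1]{bhs}. Let $f: X \ra Y$ be a map of simply connected spaces whose homotopy groups are $p$--power torsion, so that all conditions at height $0$ hold automatically.

\begin{enumerate}
\item[(a)] \cite[Thm.~1.2]{bhs} If $\Omega f$ is a $T(i)$--equivalence, then $f$ is a $v_i$--periodic equivalence.
\item[(b)] \cite[Thm.~1.3]{bhs} If $f$ is $(n+2)$--connected and is a $v_i$--periodic equivalence for $1 \leq i \leq n$, then $\Omega f$ is a $T(i)$--equivalence for $1 \leq i \leq n$.
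\item[(c)] \cite[Thm.~1.1]{bhs} $\Omega X$ is $T(i)$--acyclic for $1 \leq i \leq n$ if and only if $X$ is $(n+1)$--connected and its $v_i$--periodic homotopy groups vanish for $1 \leq i \leq n$.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{homotopy cor}]
The homotopy groups of $X$ and $Y$ are finite $p$--groups. By Theorem~\ref{loop theorem} and Corollary~\ref{height cor}, $\Omega f$ is a $K(n)$--equivalence if and only if it is a $T(i)$--equivalence for all $1 \leq i \leq n$. So (1) follows from (a) and (b). Taking $Y$ to be a point, (2) follows from (c).
\end{proof}

\section{The Bousfield--Kuhn functor and the proof of Theorem~\ref{BK theorem}} \label{BK section}

We recall the model of $\Svn$ used in \cite[\S 3]{heuts}, which is based on \cite{b2}. One fixes a finite complex $\Sigma V$ of type $n+1$, and an integer $d \geq 1$ determined by its connectivity. Let $\mathcal L$ be the $\infty$--category of pointed, $d$--connected, $p$--local spaces which are null with respect to $\Sigma V$. Let $\ell$ be the localization functor from pointed $d$--connected spaces to $\mathcal L$. Then $\Svn \subset \mathcal L$ consists of the spaces whose $v_i$--periodic homotopy groups vanish for $0 \leq i < n$. We use the following facts from \cite[\S\S 3--4]{heuts}.

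\begin{enumerate}
\item[(i)] $\Svn$ is closed under colimits in $\mathcal L$. It is compactly generated by objects $\ell K$, with $K$ a finite complex.
\item[(ii)] $\Phi$ has a left adjoint $\Theta$, and $L_{T(n)}\Sigma^{\infty}\Theta E \simeq E$ naturally in $E$. The adjunction is monadic \cite{ehmm}.
\item[(iii)] There are spectra $\partial_r$ with $\Sigma_r$--action, and a natural equivalence
$$ \Phi\Theta E \simeq L_{T(n)}\bigvee_{r \geq 1} (\partial_r \sm E^{\sm r})_{h\Sigma_r}.$$
\end{enumerate}

Heuts's proof of (iii) relies on N.~Kuhn's theorem \cite{kuhn} that polynomial functors split after $T(n)$--localization. What we need from (iii) is that $\Phi\Theta$ preserves $K(n)$--equivalences.

For a pointed connected space $Z$, let $U(Z) = L_n^f\Sigma^{\infty}_+\Omega Z$. This is an $L_n^f$--local $\E_1$--ring.

\begin{lem} \label{U lem}
The restriction of $U$ to $\Svn$ preserves colimits, and takes maps between compact objects to finitely presented maps.
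\end{lem}

\begin{proof}
By Lemma~\ref{compact lem}, $U$ preserves colimits of pointed connected spaces, and takes finite complexes to compact $L_n^f$--local rings. For connected $Z$, the ring $U(\Sigma Z)$ is the tensor algebra on $L_n^f\Sigma^{\infty}Z$. Since $V$ has type $n+1$, it follows that $U$ inverts the maps $\Sigma^iV \ra *$ for $i \geq 1$. It also inverts $p$--local equivalences of simply connected spaces. Hence $U$ inverts $Z \ra \ell Z$, and so it preserves colimits in $\mathcal L$.

By (i), $U$ then preserves colimits in $\Svn$, and takes compact objects to compact $L_n^f$--local rings. So if $X \ra Y$ is a map of compact objects, $U(Y)$ is compact among $L_n^f$--local rings under $U(X)$. As $L_n^f$ is smashing, every ring under $U(X)$ is $L_n^f$--local. Thus $U(X) \ra U(Y)$ is finitely presented.
\end{proof}

\begin{lem} \label{PBW lem}
Let $f$ be any map in $\Svn$. If $\Phi f$ is a $K(n)$--equivalence, then so is $U(f)$.
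\end{lem}

\begin{proof}
Since $\Theta$ preserves suspensions, there is a natural equivalence $\Theta E \simeq \ell \Sigma \Theta(\Sigma^{-1}E)$. So $U(\Theta E)$ is naturally the tensor algebra on $L_n^f\Sigma^{\infty}\Theta(\Sigma^{-1}E)$. By (ii), the functor $U\Theta$ therefore preserves $K(n)$--equivalences.

By monadicity, each $X \in \Svn$ is the geometric realization of the simplicial object $\Theta(\Phi\Theta)^{\bullet}\Phi X$. Lemma~\ref{U lem} then gives a natural equivalence of spectra
$$ U(X) \simeq |\,U\Theta(\Phi\Theta)^{\bullet}\Phi X\,|.$$
If $\Phi f$ is a $K(n)$--equivalence, then by (iii) and the previous paragraph, $f$ induces a $K(n)$--equivalence in every simplicial degree. So it induces one on realizations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{BK theorem}]
By Lemmas \ref{U lem} and \ref{PBW lem}, $U(f)$ is a finitely presented $K(n)$--equivalence of $\E_1$--rings. By Corollary~\ref{ring cor}, it is a $T(n)$--equivalence. Equivalently, $\Omega f$ is a $T(n)$--equivalence.

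The objects of $\Svn$ are simply connected, with $p$--power torsion homotopy groups. So statement (a) of \S\ref{loop section} shows that $f$ is a $v_n$--periodic equivalence, and hence an equivalence in $\Svn$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{free lem}}

As in Smith's construction, we split $W$ off a smash power of a projective space. As in Mitchell's, freeness comes from a Steinberg module.

Let $q = p^{r+1}$, and let $H = \widetilde H^*(\mathbb CP^q;\F_p)$, a vector space of dimension $q$. The dual of $P(r)$ is
$$ \F_p[\xi_1, \dots, \xi_{r+1}]/(\xi_1^{p^{r+1}}, \xi_2^{p^r}, \dots, \xi_{r+1}^p).$$
This is the ring of functions on a finite group scheme $G$, which is killed by the $(r+1)^{st}$ power of Frobenius. The action of $G$ on $H$ sends the generator $x \in H^2$ to $\sum_i x^{p^i} \otimes \xi_i$, where $\xi_0 = 1$. Each of $\xi_1, \dots, \xi_{r+1}$ thus occurs as a matrix coefficient. So $G$ is a closed subgroup of the $(r+1)^{st}$ Frobenius kernel of $GL(H)$.

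Let $St$ be the Steinberg module of $GL(H)$ with highest weight
$$\lambda = (q-1)\cdot(q-1, q-2, \dots, 1, 0).$$
It is projective over this Frobenius kernel \cite[II.10.2]{jantzen}. Hence it is projective over $G$, and so it is free over the local algebra $P(r)$.

The module $St$ is a simple Weyl module, so it is the indecomposable tilting module of highest weight $\lambda$. Let $N = |\lambda|$. The indecomposable summands of $H^{\otimes N}$ are the indecomposable tilting modules whose highest weights are the $p$--regular partitions of $N$ with at most $q$ parts (see \cite{donkin} and \cite[II.E]{jantzen}). The parts of $\lambda$ are distinct, so $St$ is among these summands.

The map $\F_p[\Sigma_N] \ra \operatorname{End}_{GL(H)}(H^{\otimes N})$ is onto, so $St$ is the image of an idempotent of $\F_p[\Sigma_N]$. Because $\mathbb Q[\Sigma_N]$ is split semisimple, the ring $\Z_{(p)}[\Sigma_N]$ is semiperfect, and this idempotent lifts to it.

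Let $W$ be the corresponding summand of the $p$--local spectrum $\Sigma^{\infty}(\mathbb CP^q)^{\sm N}$. Its homology is finitely generated, free, and concentrated in even degrees, so $W$ is a finite spectrum with only even cells. Its mod $p$ cohomology is $St$, which is nonzero and free over $P(r)$. \qed

\end{document}
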